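\documentclass{article}

\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsfonts,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{setup}[theorem]{Setup}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\ii}{^{-1}}
\newcommand{\rchi}{\overline{\chi}}
\newcommand{\rrk}{\overline{\operatorname{rk}}}
\newcommand{\bt}{b^{(2)}}
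\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Confdim}{Confdim}
\DeclareMathOperator{\Mod}{Mod}

\title{The Hanna Neumann Inequality in\\ Locally Quasiconvex Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the strengthened Hanna Neumann inequality for all torsion-free, cubulated, locally quasiconvex hyperbolic groups. The proof shows that the boundaries of these groups have conformal dimension less than $2$. It also gives a Hanna Neumann inequality for top-degree $L^2$-Betti numbers in every locally indicable group.
\end{abstract}

\section{Introduction}\label{sec: intro}

For a group $H$ with a finite classifying space, put $\rchi(H)=\max\{0,-\chi(H)\}$. When $H$ is free this is the reduced rank $\rrk(H)=\max\{0,\rk(H)-1\}$. A group $G$ satisfies \emph{HN} if, for all finitely generated $U,W\le G$, all terms in the following inequality are defined and
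\begin{equation}\label{eq: HN}
\sum_{UxW\in U\backslash G/W}\rchi(U\cap xWx\ii)\;\le\;\rchi(U)\,\rchi(W).
\end{equation}
For free groups this is the strengthened Hanna Neumann conjecture, proved by Friedman \cite{friedman} and Mineyev \cite{mineyev}. Jaikin-Zapirain \cite{jaikin2017} gave another proof. Antol\'in and Jaikin-Zapirain \cite{AJ} proved HN for surface groups. Their method was extended to limit groups and to graphs of free groups with cyclic edge groups (under a relative hyperbolicity assumption) by Brown--Kharlampovich \cite{BrK} and Fisher--Morales \cite{FM}. The groups in these results are all built from splittings over abelian subgroups.

Hyperbolic groups can fail HN. Let $G$ be the fundamental group of a closed fibered hyperbolic $3$-manifold, let $U$ be the fiber subgroup, and let $W\not\le U$ be free of rank $2$. Then $U\cap W$ has infinite rank.

This example is excluded if $G$ is \emph{locally quasiconvex}, that is, if all its finitely generated subgroups are quasiconvex. Under such hypotheses the rank of a subgroup controls its geometry. Kohav and Lazarovich \cite{KL} showed that free quasiconvex subgroups of a given rank are modeled on trees with uniform constants, and deduced an ascending chain condition. Lazarovich and Munro \cite{LM} showed that the intersection of two torsion-free locally quasiconvex subgroups of a fixed hyperbolic group has rank bounded by some function of their ranks. Antol\'in and Jaikin-Zapirain \cite{AJ} conjectured that the sharp inequality \eqref{eq: HN}, written with first $L^2$-Betti numbers, holds in every torsion-free locally quasiconvex hyperbolic group. We prove this for groups that are \emph{cubulated}, meaning that they act geometrically on a CAT(0) cube complex.

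\begin{theorem}\label{thm: main}
Every torsion-free, cubulated, locally quasiconvex hyperbolic group satisfies HN.
\end{theorem}

The theorem applies to torsion-free convex cocompact Kleinian groups of infinite covolume. By work of Linton \cite{linton1,linton2}, it applies to one-relator groups whose two-generator subgroups are all free. We do not settle the conjecture without a further hypothesis, but we know of no locally quasiconvex hyperbolic group that is not cubulated. For ranks we obtain a bilinear bound.

\begin{corollary}\label{cor: rank}
For $G$ as in Theorem~\ref{thm: main} there is a constant $C$ such that, for all finitely generated $U,W\le G$,
\[
\sum_{UxW}\rrk(U\cap xWx\ii)\le C\,\rrk(U)\,\rrk(W).
\]
\end{corollary}

The proof of Theorem~\ref{thm: main} passes through an invariant of the boundary.

\begin{definition}
The \emph{conformal dimension} $\Confdim(\partial G)$ of a non-elementary hyperbolic group $G$ is the infimum of those $Q$ for which $\partial G$ has an Ahlfors $Q$-regular metric that is quasisymmetrically equivalent to a visual metric.
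\end{definition}

The hyperbolic groups in the earlier results on HN have conformal dimension at most $1$, by Carrasco--Mackay \cite{CM}. The $3$-manifold group above has conformal dimension exactly $2$. Theorem~\ref{thm: main} is the combination of the next two statements. The first allows torsion, and the second does not assume a cubulation.

\begin{theorem}\label{thm: confdim}
If $G$ is a non-elementary, cubulated, locally quasiconvex hyperbolic group, then $\Confdim(\partial G)<2$.
\end{theorem}

\begin{theorem}\label{thm: confdim implies HN}
If $G$ is a non-elementary, torsion-free, locally quasiconvex hyperbolic group with $\Confdim(\partial G)<2$, then $G$ satisfies HN.
\end{theorem}

Theorem~\ref{thm: confdim} is a group-theoretic counterpart of Sullivan's theorem \cite{sullivan} that a convex cocompact Kleinian group of infinite covolume has a limit set of dimension less than $2$. Its proof combines the uniform constants of \cite{KL} with Jaikin-Zapirain's theorem on compressed subgroups of free groups \cite{jaikin2024}.

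Theorem~\ref{thm: confdim implies HN} rests on an inequality for $L^2$-Betti numbers that holds in all degrees (Theorem~\ref{thm: visible HN}). In the top degree it needs no geometric assumption. Recall that a group is \emph{locally indicable} if each of its non-trivial finitely generated subgroups maps onto $\bbZ$.

\begin{theorem}\label{thm: top degree}
Let $G$ be a countable locally indicable group of cohomological dimension at most $n$. If $U,W\le G$ have finite $n$-th $L^2$-Betti numbers, then
\[
\sum_{UxW}\bt_n(U\cap xWx\ii)\le \bt_n(U)\,\bt_n(W).
\]
\end{theorem}

The case $n=1$ is the theorem of Friedman and Mineyev. In higher degrees, Mineyev \cite{mineyev} obtained inequalities of this kind for complexes that satisfy his deep-fall condition.

\section{Outline}\label{sec: outline}

We first describe the argument when $G$ is free. The number $\rchi(K)$ is the von Neumann dimension of the space of $\ell^2$-cycles on the minimal subtree of $K$. A cycle for $U\cap xWx\ii$ is also a cycle for $U$, so we can add up cycles that come from different translates of the tree of $W$. This sum map is usually not injective, because such cycles can cancel.

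To prevent cancellation, attach an indeterminate to each translate and weight the cycle on that translate by the $j$-th power of its indeterminate. This gives one sum map for every $j\ge0$. Together these maps are injective. A Wronskian argument over a division ring shows that the first $\rchi(W)$ of them are already injective. Each has a target of dimension $\rchi(U)$, and \eqref{eq: HN} follows.

Twisting by indeterminates is an idea from \cite{jaikin2017,AJ}, where it is combined with finite quotients. Here the indeterminates are indexed by all of $G/W$, so no finite quotients are needed.

The argument uses two properties of a free group. It is locally indicable, which provides the division ring. Also, a non-zero $\ell^2$-homology class of a subgroup stays non-zero in the whole group. We call a subgroup with the second property \emph{visible}. In a hyperbolic group visibility can fail, since a cycle may bound an infinite $2$-chain. In the $3$-manifold example, every class dies.

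A cycle is detected by pairing it with a function of finite energy, so we need many such functions. In \S\ref{sec: compressed}--\S\ref{sec: continua} we construct them on locally quasiconvex free-by-cyclic groups. In \S\ref{sec: confdim} we use them to prove Theorem~\ref{thm: confdim}. In \S\ref{sec: extending} we show that quasiconvex subgroups are visible when the conformal dimension is less than $2$. In \S\ref{sec: intersections}, which is independent of \S\ref{sec: compressed}--\S\ref{sec: extending}, we carry out the argument above. The remaining statements are deduced in \S\ref{sec: HN}.

\section{Preliminaries}\label{sec: prelims}

\begin{notation}
All groups are countable. If $G$ is hyperbolic, $X$ denotes a Cayley graph for a finite generating set, and closures are taken in $X\cup\partial G$. The \emph{energy} of a complex function $u$ on the vertices of a graph is the sum of $|u(y)-u(y')|^2$ over all edges $yy'$. A group is \emph{free-by-cyclic} if it maps onto $\bbZ$ with free kernel, possibly of infinite rank.
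\end{notation}

\begin{theorem}[Kohav--Lazarovich {\cite[Theorem 1.3]{KL}}]\label{thm: KL}
Let $G$ be hyperbolic and let $r\ge1$. Every free quasiconvex subgroup $L\le G$ of rank at most $r$ acts freely on a metric tree that has an $L$-equivariant quasi-isometric embedding into $X$, with constants depending only on $X$ and $r$.
\end{theorem}

For a group $G$, let $\calN_G\subset\ell^2(G)$ be its von Neumann algebra, and let $\calU_G$ be the algebra of affiliated operators. We use the following standard properties; see \cite[Chapter 8]{luck}.

\begin{fact}\label{fact: affiliated}
\begin{enumerate}
\item Given finitely many $y_i\in\calU_G$, there are $s,s'\in\calN_G$, invertible in $\calU_G$, such that all $sy_i$ and $y_is'$ lie in $\calN_G$.
\item Every $\calU_G$-module is flat. If one free $\calU_G$-module embeds in another of finite rank $m$, then its rank is at most $m$.
\item For $K\le G$, the algebra $\calN_K$ consists of the elements of $\calN_G$ supported on $K$. Restricting supports defines a faithful conditional expectation $E_K\colon\calN_G\to\calN_K$. An element $y\in\calU_G$ lies in $\calU_K$ if and only if its polar part and the spectral projections of $|y|$ lie in $\calN_K$.
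\end{enumerate}
\end{fact}

Write $\calH_n(K)=H_n(K;\calU_K)$. This is a left $\calU_K$-module of dimension $\bt_n(K)$. An inclusion $K\le G$ induces a $\calU_K$-linear map $\calH_n(K)\to\calH_n(G)$. For $x\in G$, the image of $\calH_n(xKx\ii)$ is $x$ times the image of $\calH_n(K)$.

\begin{definition}
A subgroup $K\le G$ is \emph{visible in degree $n$} if $\calH_n(K)\to\calH_n(G)$ is injective.
\end{definition}

The source of this map has coefficients in $\calU_K$. Injectivity with coefficients in $\calU_G$ is a much stronger condition, which in degree $1$ is called \emph{$L^2$-independence} \cite{AJ}.

\begin{theorem}[Jaikin-Zapirain--L\'opez-\'Alvarez \cite{JL}]\label{thm: atiyah}
If $G$ is locally indicable, then the division closure $\calD_G$ of $\bbC G$ in $\calU_G$ is a division ring.
\end{theorem}

In this case $\calH_n(K)=\calU_K\otimes_{\calD_K}H_n(K;\calD_K)$ is free of rank $\bt_n(K)$ for every $K\le G$.

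A finitely generated subgroup $J$ of a free group $E$ is \emph{compressed} if $\rk(J)\le\rk(L)$ whenever $J\le L\le E$. A \emph{cocycle} is a map $c$ to a left module with $c(xy)=c(x)+xc(y)$.

\begin{theorem}[Jaikin-Zapirain \cite{jaikin2024}]\label{thm: jaikin}
A compressed subgroup $J$ of a finitely generated free group $E$ is $L^2$-independent in $E$. Consequently every cocycle $J\to\calU_E$ extends to $E$.
\end{theorem}

For the second sentence, note that $L^2$-independence says that the matrix of Fox derivatives of a basis of $J$ has independent rows over $\calD_E$. This matrix therefore has a right inverse.

\section{Compressed subgroups}\label{sec: compressed}

In this section and the next we use the following data.

\begin{setup}\label{setup}
$G$ is a one-ended locally quasiconvex hyperbolic group, and $\phi\colon G\to\bbZ$ is an epimorphism with free kernel $F$. By Feighn--Handel \cite{FH}, after choosing the sign of $\phi$, the group $G$ is an HNN extension
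\begin{equation}\label{eq: HNN}
G=\langle B,t\mid t\ii at=\theta(a),\ a\in A\rangle,
\end{equation}
where $\phi(t)=1$, the subgroup $B\le F$ is finitely generated, and $A$ is a free factor of $B$. Since $G$ is one-ended, $A\ne1$.

Let $X$ be the Cayley graph for a basis of $B$ together with $t$. The function $\phi$ is $1$-Lipschitz on $X$, and we call it the \emph{height}. Among the subgroups of $F$ that contain $A$, choose one of least rank. Denote it by $\bar A$, and put $r=\rk(\bar A)$.
\end{setup}

The subgroup $\bar A$ is compressed in $F$. Since $F$ is normal, so are its conjugates in $G$. We show that two conjugates at very different heights are also compressed together.

\begin{proposition}\label{prop: compressed}
There is $N\ge1$ such that for every $y\in G$ of height $N$, the subgroup $J=\langle\bar A,y\bar Ay\ii\rangle$ is the free product $\bar A*y\bar Ay\ii$ and is compressed in $F$.
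\end{proposition}

\begin{proof}
Suppose $J\le L\le F$ and $\rk(L)\le2r$. The subgroup $L$ is free and quasiconvex. Let $\iota\colon T_L\to X$ be the map of Theorem~\ref{thm: KL}; we may assume that it takes values in vertices.

The minimal subtree of $\bar A$ in $T_L$ is a union of axes. The image of each axis is a uniform quasi-geodesic with endpoints in the limit set of $\bar A$. By the Morse lemma and the quasiconvexity of $\bar A$, this image lies within a distance $D$ of $\bar A\subset X$, where $D$ depends only on $X$ and $\bar A$. In the same way, the minimal subtree of $y\bar Ay\ii$ is mapped within distance $D$ of $y\bar A$. So $\phi\circ\iota$ takes values in $[-D,D]$ on the first subtree, and in $[N-D,N+D]$ on the second.

Take $N>2D$. As $L\le\ker\phi$, the function $\phi\circ\iota$ descends to the graph $L\backslash T_L$. The two subtrees therefore project to disjoint connected subgraphs. The fundamental group of each subgraph is a subgroup of $F$ that contains a conjugate of $\bar A$, so it has rank at least $r$. Hence $\rk(L)\ge2r$.

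This applies to $L=J$. Thus $J$ has rank exactly $2r$ and is compressed. Bases of the two factors form a generating set of size $2r$, which must be a basis of $J$.
\end{proof}

\section{Separating continua}\label{sec: continua}

Fix $N$ as in Proposition~\ref{prop: compressed}. Let $T$ be the Bass--Serre tree of \eqref{eq: HNN}. Its edge $yA$ joins $yB$ to $ytB$, and the vertex $yB$ has height $\phi(y)$. Through the map $y\mapsto yB$, each edge of $T$ divides $G$ into two \emph{half-spaces}.

A geodesic of $X$ enters and leaves a half-space of $yA$ only along edges issuing from $yA$, and $A$ is quasiconvex. So half-spaces are uniformly quasiconvex. Fix $\kappa$ such that any geodesic line with both endpoints in the closure of a half-space stays within distance $\kappa$ of that half-space.

\begin{lemma}\label{lem: function}
Let $e^-$ be an edge of $T$ between heights $k$ and $k+1$, and let $e^+$ be an edge between heights $k+N$ and $k+N+1$. Suppose that the vertices of the shortest path between them have heights in $[k+1,k+N]$. Then some function of finite energy on $X$ equals $0$ on the half-space of $e^-$ facing away from $e^+$, and equals $1$ on the half-space of $e^+$ facing away from $e^-$.
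\end{lemma}

\begin{proof}
Put $P=\langle t^jBt^{-j}:1\le j\le N\rangle$ and $A_N=t^NAt^{-N}$. Both $A$ and $A_N$ lie in $P$. The set
\[
\Sigma=\{xt^j: x\in P,\ 1\le j\le N\}
\]
is a component of $\phi\ii[1,N]$ in $X$. It is the preimage of a subtree of $T$, and the edges leaving this subtree are $xA$ and $xt^NA$ for $x\in P$. So $G\setminus\Sigma$ is a disjoint union of half-spaces, one for each of these edges. After a translation we may assume that $e^-=A$ and $e^+=gt^NA$ with $g\in P$.

Let $A'=gt^N\bar At^{-N}g\ii$, and let $E=\langle P,\bar A,A'\rangle\le F$. By Proposition~\ref{prop: compressed} and Theorem~\ref{thm: jaikin}, there is a cocycle $E\to\calU_E$ which vanishes on $\bar A$ and equals $h\mapsto h-1$ on $A'$. Apply Fact~\ref{fact: affiliated}(1) to its values on a basis of $E$, and multiply it on the right. We get a non-zero $s\in\ell^2(E)$ and a cocycle $c\colon E\to\ell^2(E)$ with
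\[
c|_{\bar A}=0,\qquad c(h)=(h-1)s\quad\text{for }h\in A'.
\]
After a further right multiplication by an element of $E$, we have $s(1)\ne0$.

Define two functions on $E$ by
\[
v(x)=c(x)(1),\qquad w(x)=v(xg\ii)-s(gx\ii).
\]
The cocycle identity gives $v(xy)-v(x)=c(y)(x\ii)$. It follows that:
\begin{enumerate}
\item For each $y\in E$, the function $x\mapsto v(xy)-v(x)$ is square-summable. Hence so is $w-v$.
\item $v$ is constant on each coset $xA$.
\item $x\mapsto v(x)-s(x\ii)$ is constant on each coset $xA'$. Hence $w$ is constant on each coset $xA_N$.
\item $v(1)=0$ and $w(g)=-s(1)\ne0$.
\end{enumerate}

Now define $u$ on $G$. On $\Sigma$ put $u(xt^j)=v(x)$. On the half-space beyond $xA$ let $u$ be the constant $v(x)$, and on the half-space beyond $xt^NA$ let it be the constant $w(x)$. This is well defined by (2) and (3).

There are only two kinds of edges along which $u$ can change. An edge of $\Sigma$ labeled by a generator $b\in B$ contributes $|v(xt^jbt^{-j})-v(x)|^2$ to the energy. An edge from $xt^N$ to $xt^{N+1}$, with $x\in P$, contributes $|w(x)-v(x)|^2$. By (1) the energy is finite. By (4), $u/w(g)$ is the required function.
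\end{proof}

\begin{proposition}\label{prop: continua}
Let $\gamma\subset\partial G$ be compact and connected, with more than one point. There is a function of finite energy on $X$ that equals $0$ near one point of $\gamma$ and equals $1$ near another.
\end{proposition}

Here ``near'' means on the vertices in a neighborhood in $X\cup\partial G$.

\begin{proof}
Choose distinct $\xi,\eta\in\gamma$. After a translation, a geodesic from $\xi$ to $\eta$ passes through $1$. Fix an integer $R>N+\kappa$, and let $\Sigma$ be the component of $\phi\ii[-R,R]$ that contains $1$. It is at finite Hausdorff distance from a finitely generated subgroup of $F$. This subgroup is free and quasiconvex, so $\Sigma$ is quasiconvex and its limit set is totally disconnected. Hence some $\zeta\in\gamma$ is outside the closure of $\Sigma$.

The distance to $\Sigma$ tends to infinity along a geodesic ray to $\zeta$. The ray therefore ends in one of the half-spaces that make up $G\setminus\Sigma$, say the half-space $H_2$ of an edge $e_2$. Every path from $H_2$ to its complement meets $\Sigma$, so the ray also diverges from $G\setminus H_2$. That set is quasiconvex, so $\zeta$ is not in its closure.

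Suppose that $e_2$ joins heights $R$ and $R+1$; the other case is symmetric. On the path in $T$ from $B$ to $e_2$, let $e_1$ be the last edge between heights $R-N$ and $R-N+1$. The pair $e_1,e_2$ satisfies the hypothesis of Lemma~\ref{lem: function}. Let $H_1\supset H_2$ be the half-space beyond $e_1$. Any path from $1$ to $H_1$ must reach height $R-N>\kappa$, so the distance from $1$ to $H_1$ exceeds $\kappa$. Thus one of $\xi,\eta$, say $\xi$, is outside the closure of $H_1$.

The function of Lemma~\ref{lem: function} is $0$ on $G\setminus H_1$ and $1$ on $H_2$. So it is $0$ near $\xi$ and $1$ near $\zeta$.
\end{proof}

\section{Bounding the conformal dimension}\label{sec: confdim}

Bourdon and Kleiner \cite{BK2} used functions of this kind to bound the conformal dimension from above. We need a strict inequality, so we work directly with combinatorial modulus.

Let $G$ be a one-ended hyperbolic group, and give $\partial G$ a visual metric comparable to $a^{-(\cdot|\cdot)_1}$. Let $\calB_k$ be the cover by open balls of radius $2^{-k}$ centered at the points of a maximal $2^{-k}$-separated set. A weight $\rho\colon\calB_k\to[0,\infty)$ is \emph{admissible} for a family of curves $\calF$ if, for each $\gamma\in\calF$, the balls meeting $\gamma$ have total weight at least $1$. The modulus $\Mod_p(\calF,k)$ is the infimum of $\sum_b\rho(b)^p$ over admissible weights. It is subadditive in $\calF$. Let $\calF_\delta$ be the family of curves of diameter at least $\delta$.

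\begin{theorem}[{\cite[\S3]{BK1}, \cite{carrasco1}}]\label{thm: modulus}
For small $\delta>0$ and for $1\le p\le\Confdim(\partial G)$, the numbers $\Mod_p(\calF_\delta,k)$ are bounded away from $0$ as $k\to\infty$.
\end{theorem}

The lower bound for all $p$ up to and including the critical exponent of the modulus is in \cite{BK1}. This exponent equals the conformal dimension by a theorem of Keith--Kleiner and Carrasco Piaggio \cite{carrasco1}.

\begin{proposition}\label{prop: free by cyclic}
If $G$ is a non-elementary locally quasiconvex hyperbolic group which is virtually free-by-cyclic, then $\Confdim(\partial G)<2$.
\end{proposition}

\begin{proof}
Passing to a subgroup of finite index, we may assume that $G$ is free-by-cyclic. By \cite{carrasco2}, $\Confdim(\partial G)$ is the maximum of the conformal dimensions of the one-ended factors in the Grushko decomposition, and is $0$ if there are none. These factors are again locally quasiconvex and free-by-cyclic. So we may assume Setup~\ref{setup}.

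Fix $\delta>0$, and let $\gamma$ be a continuum of diameter at least $\delta$. Let $u$ be the function of Proposition~\ref{prop: continua}. Choose open sets $O_0,O_1\subset\partial G$ that meet $\gamma$, such that $u=i$ near every point of the closure of $O_i$. Let $\calF$ be the family of curves that meet both sets. We claim that $\Mod_2(\calF,k)\to0$.

For $b\in\calB_k$, let $y_b$ be the vertex at distance $r_k=\lfloor k\log_a2\rfloor$ from $1$ on a geodesic ray to the center of $b$. There is a constant $C$ such that the map $b\mapsto y_b$ is at most $C$-to-one, and such that $d(y_b,y_{b'})\le C$ when $b$ meets $b'$. Put
\[
\rho(b)=\max\{|u(y_b)-u(y_{b'})| : b'\cap b\ne\emptyset\}.
\]
For large $k$ we have $u(y_b)=i$ whenever $b$ meets $O_i$. The balls that meet a curve of $\calF$ contain a chain from $O_0$ to $O_1$, so $\rho$ is admissible. The sum $\sum\rho(b)^2$ is at most a constant times the energy of $u$ outside the ball of radius $r_k-C-1$. This tends to $0$, which proves the claim.

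The continua of diameter at least $\delta$ form a compact set in the Hausdorff topology, and meeting both $O_0$ and $O_1$ is an open condition. So finitely many families $\calF$ cover $\calF_\delta$. Thus $\Mod_2(\calF_\delta,k)\to0$, and Theorem~\ref{thm: modulus} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: confdim}]
Linton \cite[Appendix]{FLS}, building on Kielak--Linton \cite{KiL}, proved that cubulated locally quasiconvex hyperbolic groups are virtually free-by-cyclic. Apply Proposition~\ref{prop: free by cyclic}.
\end{proof}

\section{Extending functions}\label{sec: extending}

In this section $G$ is a non-elementary torsion-free hyperbolic group with $\Confdim(\partial G)<2$. Fix $Q<2$ and an Ahlfors $Q$-regular metric $d$ on $\partial G$, of diameter less than $1$, that is quasisymmetrically equivalent to a visual metric.

We recall the graph of Bourdon and Pajot \cite[\S2]{BP}. For $k\ge0$ let $V_k$ be a maximal $2^{-k}$-separated subset of $\partial G$. Let $V$ be the graph on $\bigsqcup_kV_k$ in which $v\in V_k$ and $w\in V_l$ are adjacent if $|k-l|\le1$ and $d(v,w)\le4\cdot2^{-\min(k,l)}$. It has bounded degree, and there is a quasi-isometry $X\to V$ that induces the identity on $\partial G$.

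A function on $\partial G$ defines a function on $V$ by evaluation. If it is Lipschitz, then the resulting function has finite energy, because $\sum_k2^{kQ}2^{-2k}<\infty$.

\begin{lemma}\label{lem: density}
Let $K\le G$ be a non-elementary quasiconvex subgroup, and choose Cayley graphs $Y\subset X$ for $K\le G$. For every function $u$ of finite energy on $Y$ there are functions $f_n$ of finite energy on $X$ such that the energy of $u-f_n|_Y$ tends to $0$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the limit set of $K$. Choose each $V_k$ to contain a maximal $2^{-k}$-separated subset $V_k'$ of $\Lambda$, and let $V'\subset V$ be the subgraph spanned by these subsets. In both graphs, the distance between $v\in V'_k$ and $w\in V'_l$ is
\[
k+l+2\log_2\big(d(v,w)+2^{-k}+2^{-l}\big)
\]
up to a bounded error. Both $V'\subset V$ and $Y\subset X$ are at finite Hausdorff distance from the union of the rays from a base point to $\Lambda$. So the pairs $(X,Y)$ and $(V,V')$ are quasi-isometric.

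Composition with a quasi-isometry multiplies energy by at most a constant. Composition with a map at bounded distance from the identity changes a function of finite energy by a square-summable function, and square-summable functions can be extended by zero. It is therefore enough to prove the lemma for $(V,V')$.

Let $u$ have finite energy on $V'$, and fix $n$. Constants denoted by $C$ do not depend on $n$. Take a partition of unity $\{\psi_v\}_{v\in V'_n}$ on $\Lambda$, with $\psi_v$ supported in $B(v,2^{1-n})$ and $C2^n$-Lipschitz. Extend $\sum_vu(v)\psi_v$ to a Lipschitz function $h$ on $\partial G$. Let $f_n$ equal $u$ on $V'_0\sqcup\dots\sqcup V'_n$, and equal $h$ at all other vertices of $V$. Then $f_n$ has finite energy.

For $v\in V'_n$, let $o(v)$ be the oscillation of $u$ on $V'_n\cap B(v,2^{5-n})$. This set has bounded diameter in $V'$, so $\sum_vo(v)^2\to0$ as $n\to\infty$. On $\Lambda\cap B(v,2^{3-n})$ the function $h$ is $C2^no(v)$-Lipschitz and differs from $u(v)$ by at most $o(v)$. For $k\ge n$, at most $C2^{Q(k-n)}$ points of $V'_k$ lie in $B(v,2^{-n})$. Hence the energy of $f_n$ on the levels $k\ge n$ of $V'$ is at most
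\[
C\sum_{v\in V'_n}o(v)^2\sum_{k\ge n}2^{(Q-2)(k-n)},
\]
which tends to $0$. The energy of $u$ on these levels also tends to $0$, and $f_n=u$ on the levels $k\le n$.
\end{proof}

\begin{proposition}\label{prop: visible}
Every quasiconvex subgroup $K\le G$ is visible in degree $1$.
\end{proposition}

\begin{proof}
If $K$ is trivial or infinite cyclic, then $\calH_1(K)=0$. Otherwise take $Y\subset X$ as in Lemma~\ref{lem: density}, and compute homology from finite presentations on the chosen generators. By the polar decomposition of the second boundary map, a $1$-chain with coefficients in $\calN_G$ is a boundary over $\calU_G$ if and only if it lies in the $\ell^2$-closure of the finitely supported cycles of $X$. Equivalently, it is orthogonal to $df$ for every function $f$ of finite energy on $X$. The same holds for $K$ and $Y$.

Let $z$ be a cycle that represents a class in the kernel of $\calH_1(K)\to\calH_1(G)$. By Fact~\ref{fact: affiliated}(1) we may assume that $z$ has coefficients in $\calN_K$. It is supported on $Y$, and it is orthogonal to $df$ for every $f$ of finite energy on $X$. By Lemma~\ref{lem: density} it is orthogonal to $du$ for every $u$ of finite energy on $Y$. So its class is zero.
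\end{proof}

\begin{lemma}\label{lem: b2}
We have $\cd G\le2$ and $\bt_2(G)=0$.
\end{lemma}

\begin{proof}
The topological dimension of $\partial G$ is at most $Q$, and so at most $1$. Let $Z$ be a contractible Rips complex for $G$. By Bestvina--Mess \cite{BM}, $\cd G\le2$ and the connecting map $\check H^1(\partial G;\bbZ)\to H^2_c(Z;\bbZ)$ is an isomorphism. In a finitely generated projective resolution of length $2$, every $2$-cochain is a cocycle. So the classes from $H^2_c(Z;\bbZ)$ span a dense subspace of the reduced $\ell^2$-cohomology in degree $2$. We show that they all vanish there.

A class in $\check H^1(\partial G;\bbZ)$ is represented by a map $\partial G\to\bbR/\bbZ$, which we may take to be Lipschitz. Evaluate it on $V$ and pull it back to the vertices of $Z$. Lift its increment along each edge to a real number of least absolute value. This defines a square-summable $1$-cochain $\omega$. Its coboundary $d\omega$ is integral and finitely supported. It is the obstruction to extending the map over $Z$, so it represents the corresponding class in $H^2_c(Z;\bbZ)$. That class is thus an $\ell^2$-coboundary.
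\end{proof}

\section{Bounding intersections}\label{sec: intersections}

We now leave hyperbolic groups and prove the following.

\begin{theorem}\label{thm: visible HN}
Let $G$ be locally indicable, and let $U,W\le G$ have finite $n$-th $L^2$-Betti numbers. If $W$ and all the subgroups $U\cap xWx\ii$ are visible in degree $n$, then
\[
\sum_{UxW}\bt_n(U\cap xWx\ii)\le\bt_n(U)\,\bt_n(W).
\]
\end{theorem}

We begin with a form of the commuting square property of subgroup algebras.

\begin{lemma}\label{lem: disjoint}
Let $P,Q$ be subgroups of a group $\Gamma$, and let $x$ range over representatives of $P\backslash\Gamma/Q$. Then multiplication defines an injective map
\[
\bigoplus_x\ \calU_P\otimes_{\calU_{P\cap xQx\ii}}x\,\calU_Q\longrightarrow\calU_\Gamma.
\]
\end{lemma}

\begin{proof}
Take an element $\sum_x\sum_iy_{x,i}\otimes xq_{x,i}$ of the kernel. Multiplying on the left by a unit of $\calU_P$ and on the right by a unit of $\calU_Q$, we may assume that $y_{x,i}\in\calN_P$ and $q_{x,i}\in\calN_Q$. The product $\sum_iy_{x,i}xq_{x,i}$ is supported on $PxQ$, so it vanishes for each $x$ separately. After conjugating $Q$, it is enough to treat $x=1$.

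Put $K=P\cap Q$. We have a row $y$ over $\calN_P$ and a column $q$ over $\calN_Q$ with $yq=0$. Let $g=E_K(qq^*)=E_P(qq^*)$. This is a positive matrix over $\calN_K$; let $p$ be its support projection. From $ygy^*=E_P(yqq^*y^*)=0$ we get $yp=0$. From $E_K\big((1-p)qq^*(1-p)\big)=0$ and faithfulness we get $pq=q$. Therefore $y\otimes q=y\otimes pq=yp\otimes q=0$.
\end{proof}

\begin{setup}\label{setup: wreath}
Let $G,U,W$ be as in Theorem~\ref{thm: visible HN}, and put $b=\bt_n(W)$. A basis of $H_n(G;\calD_G)$, indexed by a set $I$, identifies $\calH_n(G)$ with the module $\calU_G^{(I)}$ of finitely supported rows. Let $a_1,\dots,a_b\in\calD_G^{(I)}$ be the images of a basis of $H_n(W;\calD_W)$. Since $W$ is visible, these rows are left linearly independent over $\calU_W$.

Let $\Gamma=\bbZ[G/W]\rtimes G$, and for $K\le G$ write $\Gamma_K=\bbZ[G/W]\rtimes K$. Let $\lambda\in\Gamma$ be the basis element of $\bbZ[G/W]$ given by the coset $W$. It commutes with $W$. The group $\Gamma$ is an extension of locally indicable groups, so it is locally indicable and $\calD_\Gamma$ is a division ring.
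\end{setup}

\begin{lemma}\label{lem: wronskian}
In Setup~\ref{setup: wreath}, the map
\[
\Psi\colon\calU_\Gamma^b\to\big(\calU_\Gamma^{(I)}\big)^b,\qquad
(z_1,\dots,z_b)\mapsto\Big(\sum_iz_i\lambda^ja_i\Big)_{0\le j<b}
\]
is injective.
\end{lemma}

\begin{proof}
The matrix of $\Psi$ has entries in $\calD_\Gamma$, so it is enough to prove injectivity on $\calD_\Gamma^b$. For $k\ge0$ consider the left subspace
\[
Z_k=\Big\{z\in\calD_\Gamma^b:\ \sum_iz_i\lambda^ja_i=0\text{ for }0\le j<k\Big\}.
\]
These subspaces decrease, and $Z_{k+1}=\{z\in Z_1:z\lambda\in Z_k\}$. So the sequence is constant from the first place where two consecutive terms agree. As $\dim Z_0=b$, we have $Z_b=Z_{b+1}$. Thus $Z_b\lambda\subset Z_b$, and equality holds by dimension.

Conjugation by $\lambda$ therefore preserves $Z_b$. It fixes the basis of $Z_b$ in reduced row echelon form, because this basis is unique. If $Z_b\ne0$, we obtain a non-zero $z$ with $\sum_iz_ia_i=0$ whose entries commute with $\lambda$.

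An element of $\calN_\Gamma$ that commutes with $\lambda$ is a square-summable function which is constant on the orbits of conjugation by $\langle\lambda\rangle$. For $m\in\bbZ[G/W]$ and $g\in G$ we have, in additive notation,
\[
\lambda^k(m,g)\lambda^{-k}=\big(m+k([W]-[gW]),\,g\big).
\]
So every orbit outside $\Gamma_W$ is infinite, and the element lies in $\calN_{\Gamma_W}$. Apply this to the polar part and spectral projections of each $z_i$. By Fact~\ref{fact: affiliated}(3), $z_i\in\calU_{\Gamma_W}$.

Now $\Gamma_W\cap G=W$. By Lemma~\ref{lem: disjoint} and flatness, the $a_i$ remain independent over $\calU_{\Gamma_W}$. Hence $z=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: visible HN}]
Let $x$ range over representatives of $U\backslash G/W$. Put $K_x=U\cap xWx\ii$ and $\lambda_x=x\lambda x\ii$. The element $\lambda_x$ lies in $\Gamma_U$ and commutes with $\calU_{K_x}$. Consider the free $\calU_{\Gamma_U}$-modules
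\[
M=\bigoplus_x\ \calU_{\Gamma_U}\otimes_{\calU_{K_x}}\calH_n(K_x),\qquad
M'=\calU_{\Gamma_U}\otimes_{\calU_U}\calH_n(U).
\]
Their ranks are $\sum_x\bt_n(K_x)$ and $\bt_n(U)$. For $v\in\calH_n(K_x)$, write $v_U$ and $v_G$ for its images in $\calH_n(U)$ and $\calH_n(G)$. Define a $\calU_{\Gamma_U}$-linear map
\[
\Phi\colon M\to(M')^b,\qquad y\otimes v\mapsto\big(y\lambda_x^j\otimes v_U\big)_{0\le j<b}.
\]
By Fact~\ref{fact: affiliated}(2), it suffices to show that $\Phi$ is injective.

Since $K_x\le xWx\ii$, there are unique $w_i(v)\in\calU_W$ with $v_G=\sum_ixw_i(v)a_i$. The map $v\mapsto(xw_i(v))_i$ is $\calU_{K_x}$-linear, and it is injective because $K_x$ is visible. The double cosets $\Gamma_UxW$ are distinct, and $\Gamma_U\cap xWx\ii=K_x$. By flatness and Lemma~\ref{lem: disjoint}, the map
\[
\Theta\colon M\to\calU_\Gamma^b,\qquad y\otimes v\mapsto\big(yxw_i(v)\big)_i
\]
is injective.

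Let $\mu\colon M'\to\calU_\Gamma^{(I)}$ be given by the map $\calH_n(U)\to\calH_n(G)$ followed by multiplication. As $\lambda$ commutes with $\calU_W$,
\[
\mu(y\lambda_x^j\otimes v_U)=\sum_iyx\lambda^jw_i(v)a_i=\sum_i\big(yxw_i(v)\big)\lambda^ja_i.
\]
Thus $\mu^{\oplus b}\circ\Phi=\Psi\circ\Theta$. The right-hand side is injective by Lemma~\ref{lem: wronskian}, and so $\Phi$ is injective.
\end{proof}

\begin{lemma}\label{lem: top visible}
If $\cd G\le n$, then every subgroup $K\le G$ is visible in degree $n$.
\end{lemma}

\begin{proof}
By Shapiro's lemma, $\calH_n(K)=H_n(G;\calU_K\otimes_{\bbC K}\bbC G)$. The coefficient module embeds in $\calU_G$, by Lemma~\ref{lem: disjoint} with $Q$ trivial. Since $H_{n+1}(G;-)=0$, this embedding is injective on $H_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: top degree}]
Combine Theorem~\ref{thm: visible HN} and Lemma~\ref{lem: top visible}.
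\end{proof}

\section{The Hanna Neumann inequality}\label{sec: HN}

\begin{proof}[Proof of Theorem~\ref{thm: confdim implies HN}]
Let $H\le G$ be non-trivial and finitely generated. It is torsion-free and hyperbolic, so it has a finite classifying space. By Lemmas~\ref{lem: b2} and~\ref{lem: top visible}, $\cd H\le2$ and $\bt_2(H)=0$. Hence
\[
1-b_1(H)+b_2(H)=\chi(H)=-\bt_1(H)\le0.
\]
It follows that $\rchi(H)=\bt_1(H)$ and $b_1(H)\ge1$. In particular $G$ is locally indicable.

If $U$ and $W$ are finitely generated, then they and the subgroups $U\cap xWx\ii$ are quasiconvex. By Proposition~\ref{prop: visible} they are visible in degree $1$. Theorem~\ref{thm: visible HN} now gives \eqref{eq: HN}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
If $G$ is elementary, both sides of \eqref{eq: HN} vanish. Otherwise apply Theorems~\ref{thm: confdim} and~\ref{thm: confdim implies HN}.
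\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: rank}]
Since $\rchi=\bt_1\le\rrk$ for finitely generated subgroups, it is enough to find $C$ with $\rk(H)\le C\rchi(H)$ for all finitely generated non-cyclic $H\le G$. Such an $H$ contains a free group of rank $2$, and \eqref{eq: HN} for this pair gives $\rchi(H)\ge1$. So additive constants are harmless. If $G'\le G$ has finite index $k$, then $\rk(H)\le\rk(H\cap G')+k$ and $\rchi(H\cap G')\le k\rchi(H)$. By \cite[Appendix]{FLS} and \cite{FH}, we may therefore assume that $G$ has the form \eqref{eq: HNN}, with $A$ a free factor of the finitely generated free group $B$.

The action on the Bass--Serre tree splits $H$ as a finite graph of finitely generated free groups $H_v$, $H_e$. Put $\beta=\sum_v\rchi(H_v)$. By Theorem~\ref{thm: main}, $\beta\le\rchi(B)\rchi(H)$.

Orient the edge $yA$ from $yB$ to $ytB$. By the Kurosh theorem, the groups of the edges leaving $v$ are, up to conjugacy, factors in a single free product decomposition of $H_v$. Their ranks thus add up to at most $\rk(H_v)$, and $\sum_e\rchi(H_e)\le\beta$. Let $\tau$ be the number of trivial edge groups minus the number of trivial vertex groups. Then
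\[
\rchi(H)=\beta-\sum_e\rchi(H_e)+\tau\ge\tau.
\]
Call a vertex a \emph{sink} if its group is infinite cyclic and all edges leaving it have trivial group. Let $\sigma$ be the number of sinks, and let $m$ be the first Betti number of the graph. At most $\rk(H_v)$ edges with non-trivial group leave each vertex $v$, so $m\le1+\tau+\beta-\sigma$.

At an infinite cyclic vertex that is not a sink, the vertex group equals the group of an edge leaving it, and so it embeds in the next vertex group. Following these edges we reach a non-cyclic vertex, a sink, or one of at most $m$ disjoint cycles. Hence $H$ is generated by $m$ stable letters, at most $2\beta$ elements of non-cyclic vertex groups, and at most $\sigma+m$ further elements. This gives
\[
\rk(H)\le2m+\sigma+2\beta\le2+2\rchi(H)+4\rchi(B)\rchi(H).\qedhere
\]
\end{proof}

The proofs of HN in \cite{AJ,BrK,FM} go through the \emph{$L^2$-Hall property}: every finitely generated subgroup is $L^2$-independent in a subgroup of finite index. We did not need this property, but it follows from visibility.

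\begin{corollary}
Every group $G$ as in Theorem~\ref{thm: main} has the $L^2$-Hall property.
\end{corollary}

\begin{proof}
We may assume that $G$ is non-elementary. Let $K\le G$ be finitely generated. A basis of $H_1(K;\calD_K)$ identifies $H_1(K;\calD_G)$ with $\calD_G^b$. For a subgroup $H\ge K$ of finite index in $G$, let $Z_H\subset\calD_G^b$ be the kernel of the map to $H_1(H;\calD_G)$. It is spanned by rows over $\calD_H$, and it decreases with $H$. Choose $H_0$ for which its dimension is least. Then $Z_H=Z_{H_0}$ for all such $H\le H_0$, so the reduced row echelon basis of $Z_{H_0}$ has entries in $\calU_H$ for all these $H$.

Quasiconvex subgroups of $G$ are separable \cite{agol,HW}, so these subgroups $H$ intersect in $K$. By Fact~\ref{fact: affiliated}(3), the entries lie in $\calU_K$. The basis vectors are therefore elements of the kernel of $\calH_1(K)\to\calH_1(G)$. This kernel is zero by Theorem~\ref{thm: confdim} and Proposition~\ref{prop: visible}. So $Z_{H_0}=0$, and $K$ is $L^2$-independent in $H_0$.
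\end{proof}

\begin{thebibliography}{99}

\bibitem{agol}
I.~Agol.
\newblock The virtual Haken conjecture. With an appendix by I.~Agol, D.~Groves and J.~Manning.
\newblock {\em Doc. Math.}, 18:1045--1087, 2013.

\bibitem{AJ}
Y.~Antol\'in and A.~Jaikin-Zapirain.
\newblock The Hanna Neumann conjecture for surface groups.
\newblock {\em Compos. Math.}, 158:1850--1877, 2022.

\bibitem{BM}
M.~Bestvina and G.~Mess.
\newblock The boundary of negatively curved groups.
\newblock {\em J. Amer. Math. Soc.}, 4:469--481, 1991.

\bibitem{BK1}
M.~Bourdon and B.~Kleiner.
\newblock Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups.
\newblock {\em Groups Geom. Dyn.}, 7:39--107, 2013.

\bibitem{BK2}
M.~Bourdon and B.~Kleiner.
\newblock Some applications of $\ell_p$-cohomology to boundaries of Gromov hyperbolic spaces.
\newblock {\em Groups Geom. Dyn.}, 9:435--478, 2015.

\bibitem{BP}
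M.~Bourdon and H.~Pajot.
\newblock Cohomologie $\ell_p$ et espaces de Besov.
\newblock {\em J. Reine Angew. Math.}, 558:85--108, 2003.

\bibitem{BrK}
K.~Brown and O.~Kharlampovich.
\newblock Quantifying separability in limit groups via representations.
\newblock Preprint, 2023.

\bibitem{carrasco1}
M.~Carrasco Piaggio.
\newblock On the conformal gauge of a compact metric space.
\newblock {\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 46:495--548, 2013.

\bibitem{carrasco2}
M.~Carrasco Piaggio.
\newblock Conformal dimension and canonical splittings of hyperbolic groups.
\newblock {\em Geom. Funct. Anal.}, 24:922--945, 2014.

\bibitem{CM}
M.~Carrasco and J.~M. Mackay.
\newblock Conformal dimension of hyperbolic groups that split over elementary subgroups.
\newblock {\em Invent. Math.}, 227:795--854, 2022.

\bibitem{FH}
M.~Feighn and M.~Handel.
\newblock Mapping tori of free group automorphisms are coherent.
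\newblock {\em Ann. of Math.}, 149:1061--1077, 1999.

\bibitem{FLS}
S.~P. Fisher, M.~Linton and P.~S\'anchez-Peralta.
\newblock Coherent RFRS groups. With an appendix by M.~Linton.
\newblock Preprint, 2026.

\bibitem{FM}
S.~P. Fisher and I.~Morales.
\newblock The Hanna Neumann Conjecture for graphs of free groups with cyclic edge groups.
\newblock Preprint, 2023.

\bibitem{friedman}
J.~Friedman.
\newblock Sheaves on graphs, their homological invariants, and a proof of the Hanna Neumann conjecture.
\newblock {\em Mem. Amer. Math. Soc.}, 233(1100), 2015.

\bibitem{HW}
F.~Haglund and D.~T. Wise.
\newblock Special cube complexes.
\newblock {\em Geom. Funct. Anal.}, 17:1551--1620, 2008.

\bibitem{jaikin2017}
A.~Jaikin-Zapirain.
\newblock Approximation by subgroups of finite index and the Hanna Neumann conjecture.
\newblock {\em Duke Math. J.}, 166:1955--1987, 2017.

\bibitem{jaikin2024}
A.~Jaikin-Zapirain.
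\newblock Free groups are $L^2$-subgroup rigid.
\newblock Preprint, 2024.

\bibitem{JL}
A.~Jaikin-Zapirain and D.~L\'opez-\'Alvarez.
\newblock The strong Atiyah and L\"uck approximation conjectures for one-relator groups.
\newblock {\em Math. Ann.}, 376:1741--1793, 2020.

\bibitem{KiL}
D.~Kielak and M.~Linton.
\newblock Virtually free-by-cyclic groups.
\newblock {\em Geom. Funct. Anal.}, 34:1580--1608, 2024.

\bibitem{KL}
J.~Kohav and N.~Lazarovich.
\newblock Ascending chains of free quasiconvex subgroups.
\newblock arXiv:2405.13534, 2024.

\bibitem{LM}
N.~Lazarovich and Z.~Munro.
\newblock On intersections of locally quasiconvex subgroups.
\newblock arXiv:2608.15747, 2026.

\bibitem{linton1}
M.~Linton.
\newblock One-relator hierarchies.
\newblock {\em Duke Math. J.}, 174, 2025.

\bibitem{linton2}
M.~Linton.
\newblock The geometry of subgroups of mapping tori of free groups.
\newblock Preprint, 2025.

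\bibitem{luck}
W.~L\"uck.
\newblock {\em $L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}.
\newblock Springer, 2002.

\bibitem{mineyev}
I.~Mineyev.
\newblock Submultiplicativity and the Hanna Neumann Conjecture.
\newblock {\em Ann. of Math.}, 175:393--414, 2012.

\bibitem{sullivan}
D.~Sullivan.
\newblock The density at infinity of a discrete group of hyperbolic motions.
\newblock {\em Publ. Math. IH\'ES}, 50:171--202, 1979.

\end{thebibliography}
\end{document}
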